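\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\data}{data}

\title{Linear Programming Is Optimal For All Deletion CSPs\\ Up To Almost Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

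\begin{document}
\maketitle

\begin{abstract}
Unique games have a subexponential time algorithm, so hardness results derived from them do not constrain algorithms that run in time $2^{N^{0.99}}$. We determine the approximation threshold in this regime for every constraint satisfaction problem in which variables may be deleted at a cost. The threshold is the integrality gap of the basic linear program: every gap instance yields a reduction from \textsc{3Sat} with $n$ clauses to instances with essentially the same gap and only $n^{1+o(1)}$ variables. This gives the optimal factors for vertex cover in uniform and in partite hypergraphs, for node multiway cut, and for hitting paths in acyclic digraphs. It also gives the full gap $1-\eps$ vs.\ $\eps$ for unique games with vertex deletions.

The proof rests on a rigidity theorem for Lipschitz functions on a metric space of almost linear size. We build the space from a PCP whose query pattern is invariant under translations.
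\end{abstract}

\section{Introduction}

\subsection{Unique Games and Running Time}

In a unique game each edge of a graph prescribes a bijection between the labels of its endpoints. Khot~\cite{Khot} conjectured that it is NP-hard to tell games in which a $1-\eps$ fraction of the edges can be satisfied from games in which only an $\eps$ fraction can. The conjecture implies two general theorems. The basic semidefinite program is optimal for every maximum constraint satisfaction problem (CSP)~\cite{Rag}, and the basic linear program is optimal for every strict monotone CSP~\cite{KMTV}. A proof of the conjecture has recently been announced~\cite{OAI-UG}.

These results concern polynomial time. Arora, Barak and Steurer~\cite{ABS} solve the unique games problem on $N$ vertices in time $2^{N^{\mathrm{poly}(\eps)}}$. A reduction from \textsc{3Sat} through unique games is therefore expected to have size $n^{c(\eps)}$ with $c(\eps)$ unbounded. Eldan and Moshkovitz~\cite{EM} made efficiency a goal of their work on Boolean unique games. Their reduction has linear size, but it starts from a conjecturally hard problem for which they expect the same kind of blowup.

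This leaves a basic question: which optimal hardness results survive when the algorithm is given almost exponential time? For some problems, such as \textsc{Max-3Sat}, the answer follows from almost linear PCPs~\cite{Has,MR-two}. For the problems usually handled through unique games it has been unclear. Karthik and Minzer~\cite{KM} obtain factor $k-1$ for vertex cover in $k$-uniform hypergraphs by a quasi-linear reduction, whereas the optimal factor is $k$. They ask whether a subexponential algorithm can close this gap. The corresponding question for graphs is raised in~\cite{FKLM}.

\subsection{This Work}

We answer the question for an entire class of problems.

\begin{definition}[\textsc{Deletion CSP}]
The input consists of a finite domain $D$ containing a symbol $*$, a set $V$ of variables with rational cost functions $c_v:D\to[0,1]$, and constraints $(v_1,\dots,v_h;R)$ on distinct variables. Each relation $R\subseteq D^h$ is nonempty and is closed under replacing any entry by $*$. The task is to satisfy all the constraints at minimum average cost $\E_v\,c_v(x_v)$. We denote the minimum for an instance $\cI$ by $\opt(\cI)$.
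\end{definition}

Assigning $*$ to a variable amounts to deleting it. The class contains the vertex deletion version of every CSP and every Boolean covering problem. The \emph{basic linear program} chooses a distribution $\mu_v$ on $D$ for each variable. For each constraint it chooses a distribution on $R$ with marginals $\mu_{v_1},\dots,\mu_{v_h}$. Its value $\lp(\cI)$ is the minimum of $\E_v\E_{a\sim\mu_v}c_v(a)$.

Throughout, $n$ is the number of clauses of a 3CNF formula, and a quantity is \emph{small} if it is at most $2^{O(\sqrt{\log n}\,\log\log n)}$. Hidden constants may depend on all fixed parameters.

\begin{theorem}[Main Theorem]\label{t:main}
Fix a deletion CSP instance $\cI$ and $\eps>0$. There is a deterministic polynomial time reduction from \textsc{3Sat} to deletion CSP instances $\cJ$ whose number of variables is $n$ times a small factor, such that:
\begin{itemize}
\item \emph{Completeness:} If the formula is satisfiable, then $\opt(\cJ)\le\lp(\cI)+\eps$.
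\item \emph{Soundness:} Otherwise $\opt(\cJ)\ge\opt(\cI)-\eps$.
\end{itemize}
The reduction also outputs a map from the variables of $\cJ$ to those of $\cI$. The map preserves cost functions and takes every constraint to a constraint with the same relation.
\end{theorem}

\begin{corollary}
Fix a finite set of relations and cost functions, and let $\alpha$ be the supremum of $\opt/\lp$ over the instances built from them. Linear programming estimates $\opt$ within factor $\alpha$ in polynomial time. If $\opt$ can be estimated within some constant $\alpha'<\alpha$ in time $2^{N^{1-\gamma}}$ on $N$ variables, where $0<\gamma<1$, then \textsc{3Sat} can be solved in time $2^{n^{1-\gamma+o(1)}}$.
\end{corollary}

To see this, apply Theorem~\ref{t:main} to an instance of gap larger than $\alpha'$. The reduction is unconditional and does not use~\cite{OAI-UG}. To read it as a time lower bound one assumes that \textsc{3Sat} needs time $2^{n^{1-o(1)}}$. This is the ``Almost ETH'' used in~\cite{KM2}, a weakening of the Exponential Time Hypothesis, of which a refutation has been announced~\cite{OAI-ETH}. Under the same assumption, \cite{ABS} shows that the semidefinite theorem of~\cite{Rag} does \emph{not} extend to almost exponential time.

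Here are some cases. In each, $*$ costs $1$ and all other values are free.
\begin{enumerate}
\item \emph{Vertex cover in $k$-uniform hypergraphs, $k\ge2$.} The complete hypergraph on $m$ vertices has $\lp\le1/k$ and $\opt=1-(k-1)/m$. The threshold is $k$, which answers the question of~\cite{KM}.
\item \emph{Vertex cover in $k$-partite $k$-uniform hypergraphs.} The integrality gap is $k/2$~\cite{AHK}, and the map to $\cI$ supplies the partition. The threshold is $k/2$.
\item \emph{Node multiway cut with $k$ terminals.} Take $D=[k]\cup\{*\}$, require equality along edges, and take a $k$-clique whose $i$-th vertex is restricted to $\{i,*\}$. Then $\lp\le1/2$ and $\opt=1-1/k$. The threshold is $2-2/k$, matching~\cite{GVY}.
\item \emph{Hitting all $k$-vertex paths in an acyclic digraph.} Take $D=[k-1]\cup\{*\}$ and require values to increase along arcs. The transitive tournament on $m$ vertices has $\lp\le1/k$ and $\opt=1-(k-1)/m$. The threshold is $k$.
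\item \emph{Unique games with vertex deletions, over any alphabet of size at least two.} Put all cyclic shift constraints between every two of $m$ variables. Then $\lp=0$ and $\opt=1-1/m$. So it is as hard as \textsc{3Sat} to tell whether a $1-\eps$ fraction of the vertices, or at most an $\eps$ fraction, can be labeled consistently.
\end{enumerate}
For polynomial time, the factors in the first four cases were derived from the Unique Games Conjecture in~\cite{KR,KMTV,GSS,EVW,Sve}.

\subsection{Rigid Phase Spaces}

A \emph{phase space} has three parts. The first is a finite set $\cY$ with a pseudometric $\dist$, possibly infinite. The second is an action $y\mapsto y+t$ of $\Z_M$ on $\cY$ by isometries. The third is a nonempty multiset $\cS$ of points that is invariant under the action. We give $\Z_M$ its cyclic distance.

\begin{theorem}[Rigidity]\label{t:phase}
For all $L\ge1$, $0<\sigma<1$ and $M_1\in\mathbb N$ there are a multiple $M$ of $M_1$ and a polynomial time reduction from \textsc{3Sat} to phase spaces, with $|\cS|$ at most $n$ times a small factor, such that:
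\begin{itemize}
\item If the formula is satisfiable, there is a $1$-Lipschitz map $\varphi:\cY\to\Z_M$ with $\varphi(y+t)=\varphi(y)+t$.
\item Otherwise $\E_{y\in\cS}f(y)^2\le\sigma$ for every $(L/M)$-Lipschitz function $f:\cY\to[-1,1]$ that sums to zero on each orbit.
\end{itemize}
\end{theorem}

\subsection{Main Ideas}

Standard reductions ask many independent questions at once, and this is what raises the exponent. If all questions are instead drawn from one small neighborhood, a new way to cheat appears. The provers agree on a nearby landmark and use an assignment that is valid only around it. Roughly speaking, the algorithm of~\cite{ABS} shows that in a unique game such an agreement can be kept along most edges. In a deletion CSP every constraint must hold, so the landmark has to survive \emph{every} small move. We build a space in which no landmark does.

Our starting point is OpenAI's proof of hardness for independent sets in three-colorable graphs~\cite{OAI-col}, and we take several ideas from it. A point is a circle-valued function on local assignments, with the sup metric and with links of length zero along projections. A random point is a sum of layers, as in a multilayered PCP~\cite{DGKR}, whose levels have geometrically decreasing probabilities. Lipschitz functions are decoded by Austin's junta theorem~\cite{Aus}, and lowering a level is used to bound the dependence on a layer. That proof spends one independent Label Cover constraint per layer, and its alignment lemma serves to decode a constraint between two layers.

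Two ingredients replace these. The first is a PCP whose query pattern is invariant under a group $\Gamma$ of size $n^{1+o(1)}$ and has few orbits (Section~\ref{s:pcp}). Because translations commute, we can stack any number of layers while paying for only one element of $\Gamma$. The second is a list lemma (Lemma~\ref{l:lists}). It shows that the assignments decoded from a Lipschitz function lie in short lists that do not depend on the layers at all. If an assignment did depend on them, we could charge it to a single layer. Lowering or replacing that layer would keep the assignment alive on a much larger set, and this cannot happen often.

The passage from Theorem~\ref{t:phase} to Theorem~\ref{t:main} is a long code test built from a solution of the linear program, in the manner of~\cite{KMTV}. Arcs of the circle play the role of the labels of a unique game.

\subsection{The Road Ahead}

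Our argument uses the fact that all constraints must be satisfied. It does not treat problems that pay for violated edges. In particular, we do not determine the time needed to beat the Goemans--Williamson algorithm for \textsc{Max-Cut} or for Boolean unique games. We also measure size by the number of variables, as is natural against the $2^{O(N)}$ brute force algorithm. The number of constraints in $\cJ$ is only shown to be polynomial.

\section{Preliminaries}

For a function $u$ on a product probability space, $\Inf_i(u)$ is the expected variance of $u$ in coordinate $i$. Call a distribution on $D^h$ \emph{connected} if, for every split of the coordinates into two nonempty parts, its support forms a connected bipartite graph.

\begin{lemma}[Mossel {\cite[Theorem 1.14 and Lemma 2.9]{Mos}}]\label{l:mossel}
For every connected $\nu$ on $D^h$ and $\gamma>0$ there is $\beta>0$ such that the following holds for all $K$. Draw $T_1,\dots,T_h\in D^K$ by taking $K$ independent samples from $\nu$. If $u_1,\dots,u_h:D^K\to[0,1]$ have means at least $\gamma$ and influences at most $\beta$ under the respective marginals, then $\E\prod_lu_l(T_l)>0$.
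\end{lemma}

\begin{lemma}[Junta lemma]\label{l:junta}
For all $L,\zeta>0$ there is $Q$ such that the following holds when $M\ge8L/\zeta$. If $G:\Z_M^N\to[-1,1]$ is $(L/M)$-Lipschitz for the sup metric, then there is $H\subseteq[N]$ with $|H|\le Q$ and $\sum_{\mathrm{supp}(w)\not\subseteq H}|\hat G(w)|^2\le\zeta$.
\end{lemma}
\begin{proof}
Austin~\cite[Theorem 1.1]{Aus} proved that an $L$-Lipschitz function on $[0,1]^N$ with the sup metric is within $\zeta/4$ in $L_1$ of its conditional expectation on some $Q(L,\zeta)$ coordinates. Extend $x/M\mapsto G(x)$ from the grid to such a function. The extension is within $L/M$ of the step function defined by $G$. Hence $\|G-\E[G\mid H]\|_1\le\zeta/4+2L/M\le\zeta/2$. The squared $L_2$ error is at most twice the $L_1$ error.
\end{proof}

\begin{lemma}[Low degree test, Moshkovitz--Raz \cite{MR-ldt}]\label{l:ldt}
Let $m\ge3$, let $\HH\subseteq\F$ be finite fields, and let $f:\F^m\to\F$. Assign a polynomial of degree at most $\Delta$ to every affine plane with directions in $\HH^m$. There is
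$\eps_0=O\big(m|\HH|^{-1/8}+m(m\Delta/|\F|)^{1/4}\big)$
such that for every $\beta>2\eps_0$ there are at most $2/\beta$ polynomials $P_i$ of degree at most $\Delta$ with the following property. Pick uniform $z\in\F^m$ and $h_1,h_2\in\HH^m$. With probability at most $\beta+2\eps_0$, the directions are independent, the polynomial of the plane $z+\mathrm{span}(h_1,h_2)$ agrees with $f$ at $z$, and $f(z)\ne P_i(z)$ for all $i$.
\end{lemma}

\begin{lemma}[PCP of proximity \cite{BGHSV,DR}]\label{l:pcpp}
There are absolute constants $q_0$ and $\rho_0>0$, and a polynomial time algorithm that turns a Boolean circuit into a list of tests, each reading $q_0$ bits of an input and an auxiliary proof. An accepted input has a proof that passes all tests. An input at relative distance more than $1/1000$ from all accepted inputs fails at least a $\rho_0$ fraction of the tests with any proof.
\end{lemma}

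\section{Deletion CSP Construction}

Fix $\cI$, with variable set $V$, and $0<\eps<1$. Take a rational optimal solution of its linear program and a rational $0<\eta\le\eps/4$. To \emph{erase} a tuple is to replace each entry independently by $*$ with probability $\eta$. Let $\nu_v$ and $\nu_C$ be the distributions of the variables and constraints after one erasure. Let $\nu'_v$ be the result of erasing $\nu_v$ again.

The support of $\nu_C$ lies in the relation of $C$ and is closed under inserting $*$, so $\nu_C$ is connected. Put $\gamma=\eps/(2|D|)$, and take $0<\beta<1$ from Lemma~\ref{l:mossel} that works for every $\nu_C$. Set
\[
K=\lceil2/(\eta\beta)\rceil,\qquad W=\lceil4/\eps\rceil,\qquad L=4KW,\qquad
\sigma=\frac{\eps\beta^2}{8K|V||D|}.
\]
Apply Theorem~\ref{t:phase} with $M_1=KW$, and put $r=M/(KW)$. Divide $\Z_M$ into $K$ consecutive arcs of equal length, indexed by $\Z_K$.

A \emph{table} for $v$ is an element $T$ of the support of $(\nu'_v)^{\Z_K}$. Its rotation $T^{+j}$ is defined by $T^{+j}(i+j)=T(i)$.

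\paragraph{Variables.} The instance $\cJ$ has variables $(v,y,T)$ for $v\in V$, $y\in\cS$ and tables $T$ for $v$, with cost function $c_v$. We take a constant number of copies of each, so that in a uniformly random variable $v$ and $y$ are uniform and independent, and $T\sim(\nu'_v)^{\Z_K}$. For any $y\in\cY$ and table $T$, define the distance from $(y,T)$ to a variable $(v,y',T')$ to be
\[
\min\{\dist(y+jM/K,\;y')\;:\;T'=T^{+j}\},
\]
with $\min\emptyset=\infty$.

\paragraph{Constraints.} Take a constraint $(v_1,\dots,v_h;R)$ of $\cI$, a point $y\in\cY$, and tables $T_1,\dots,T_h$ with $(T_1(i),\dots,T_h(i))\in R$ for all $i$. Impose $R$ on every $h$-tuple of variables whose $l$-th member lies over $v_l$ and is within distance $r$ of $(y,T_l)$.

\medskip
There are $O(|\cS|)$ variables, the construction takes polynomial time, and $(v,y,T)\mapsto v$ is the required map to $\cI$.

\subsection{Completeness}

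Let $\varphi$ be the map of Theorem~\ref{t:phase}, and let $i(y)$ be the arc containing $\varphi(y)$. Call $y$ \emph{safe} if all phases within distance $r$ of $\varphi(y)$ lie in that arc. Give $(v,y,T)$ the value $T(i(y))$ if $y$ is safe, and $*$ otherwise.

Suppose that $(v,y',T')$ is within distance $r$ of $(y,T)$ through the rotation $j$, and that $y'$ is safe. Then $i(y')=i(y)+j$, so the variable has value $T(i(y))$. Thus each constraint sees a tuple of $R$ with some entries replaced by $*$, and is satisfied.

Since $\cS$ is invariant, $\varphi$ is uniform on it. The unsafe fraction is therefore at most $2rK/M\le\eps/2$. The two erasures add at most $2\eta\le\eps/2$ to the cost. The total is at most $\lp(\cI)+\eps$.

\section{Soundness}

Suppose that the formula is unsatisfiable, and fix an assignment satisfying $\cJ$. For $v\in V$ and $a\in D$, let $\rho_{v,a}(y,T)$ be the distance from $(y,T)$ to the nearest variable over $v$ that has value $a$. Put
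\[
g_{v,a}(y,T)=\max\{0,\,1-\rho_{v,a}(y,T)/r\}.
\]
Let $u_{v,a,y}(T)$ be the expectation of $g_{v,a}(y,T')$, where $T'$ is obtained by erasing $T$. We view $u_{v,a,y}$ as a function on the product space $\nu_v^{\Z_K}$.

\subsection{The Influences Are Small}

\begin{lemma}\label{l:inf}
For at least a $1-\eps/2$ fraction of $y\in\cS$, all influences of all the functions $u_{v,a,y}$ are at most $\beta$.
\end{lemma}
\begin{proof}
Fix $v,a$ and write $u_y=u_{v,a,y}$. On one coordinate, averaging over an erasure preserves means. It also satisfies
\[
\mathrm{Var}_{\nu_v}\big((1-\eta)g+\eta g(*)\big)=(1-\eta)^2\,\mathrm{Var}_{\nu_v}(g)\le(1-\eta)\mathrm{Var}_{\nu'_v}(g),
\]
because $\nu_v'\ge(1-\eta)\nu_v$. By the Efron--Stein decomposition,
\[
\sum_i\Inf_i(u_y)\le\max_j j(1-\eta)^j\le1/\eta.
\]

The function $g_{v,a}$ is $(1/r)$-Lipschitz in $y$. Hence $h(y)=\Inf_0(u_y)$ is $(2/r)$-Lipschitz. Also $g_{v,a}(y+jM/K,T^{+j})=g_{v,a}(y,T)$, so $h(y+jM/K)=\Inf_{-j}(u_y)$. Consider
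\[
f(y)=h(y)-\frac1K\sum_{j\in\Z_K}h(y+jM/K).
\]
This function takes values in $[-1,1]$, sums to zero on each orbit, and has Lipschitz constant $4/r=L/M$. By Theorem~\ref{t:phase}, $\E f^2\le\sigma$.

The subtracted average is at most $1/(\eta K)\le\beta/2$. So if $u_y$ has an influence above $\beta$, then $f(y+jM/K)\ge\beta/2$ for some $j$. This has probability at most $4K\sigma/\beta^2$. Take a union bound over $v$ and $a$.
\end{proof}

\subsection{Defining The Assignment}

Fix $y$ as in Lemma~\ref{l:inf}, and let $A_v=\{a:\E u_{v,a,y}\ge\gamma\}$. If a variable $(v,y,T)$ has value $a$, then $g_{v,a}(y,T)=1$. Hence at most a $|D|\gamma=\eps/2$ fraction of the variables over $(v,y)$ have values outside $A_v$. In particular $A_v$ is nonempty. Let $x_v$ be its cheapest element.

We claim that $x$ satisfies $\cI$. Consider a constraint $C=(v_1,\dots,v_h;R)$. Lemma~\ref{l:mossel} gives tables $T_1,\dots,T_h$ with all columns in $R$ and $u_{v_l,x_{v_l},y}(T_l)>0$ for each $l$. Each $T_l$ therefore has an erasure $T'_l$ with $g_{v_l,x_{v_l}}(y,T'_l)>0$. The columns of the $T'_l$ still lie in $R$. For each $l$, some variable over $v_l$ within distance $r$ of $(y,T'_l)$ has value $x_{v_l}$. These variables form a constraint of $\cJ$, so $(x_{v_1},\dots,x_{v_h})\in R$.

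The average cost of the variables over $y$ is thus at least $\E_vc_v(x_v)-\eps/2\ge\opt(\cI)-\eps/2$. Averaging over $y$ gives $\opt(\cJ)\ge\opt(\cI)-\eps$. This proves Theorem~\ref{t:main}, assuming Theorem~\ref{t:phase}.

\section{Rigid Phase Spaces From Periodic Instances}\label{s:phase}

In this section we prove Theorem~\ref{t:phase}. We start from a CSP of the following kind.

\begin{definition}[Periodic instance]
Let $\Gamma$ be a finite abelian group, $Z$ a finite set and $\Sigma$ an alphabet. Let $\cC$ be a multiset of \emph{types} $c=((g_{c,t},z_{c,t}))_{t\in[q]}\in(\Gamma\times Z)^q$. The variables are the elements of $\Gamma\times Z$. For each $p\in\Gamma$ and $c\in\cC$ there is a constraint $(p,c)$. It is an arbitrary predicate whose $t$-th \emph{slot} reads the variable $(p+g_{c,t},z_{c,t})$.

Suppose that each variable has a list of values. A constraint is \emph{$\xi$-covered} if it has a satisfying assignment that takes values from the lists in all but a $\xi$ fraction of its slots.
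\end{definition}

\begin{theorem}[Periodic PCP]\label{t:pcp}
There is an absolute constant $\xi>0$ with the following property. For all $\Lambda,\delta>0$ there are $q$, $\Sigma$ and a polynomial time reduction from \textsc{3Sat} to periodic instances in which $|\Gamma|/n$, $|Z|$ and $|\cC|$ are small. A satisfiable formula gives a satisfiable instance. For an unsatisfiable formula, no lists of size at most $\Lambda$ can $\xi$-cover a $\delta$ fraction of the constraints.
\end{theorem}

The proof is in Section~\ref{s:pcp}.

\subsection{Parameters}

Choose the following constants in order.
\begin{enumerate}
\item Let $Q$ come from Lemma~\ref{l:junta} with $\zeta=\sigma/4$. Put $\tau=\sigma/(8Q)$, $\xi_0=\xi\sigma/32$ and $B=\lceil4/(\tau\xi_0)\rceil$.
\item Let $M\ge4L/\tau$ be a multiple of $M_1$. A \emph{level} is a random $\ell\in\{0,\dots,M-1\}$ with $\Pr[\ell=l]$ proportional to $B^{-l}$.
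\item Let $d\ge2/\tau$ be even, and so large that among $d/2$ independent levels one equals $M-1$ with probability at least $1-\sigma/4$. Let $\nu_0$ be the least probability of a vector of $d$ independent levels.
\item Put $\kappa=\tau\xi_0/(4d)$. Take a rational $\theta>0$ with $2\sqrt{d\theta}\le\kappa^d/2$, and then $k$ with $(1-\theta^d)^k\le\sigma/16$.
\item Apply Theorem~\ref{t:pcp} with $\Lambda=2/(\tau\nu_0\kappa^d)$ and $\delta=\sigma/32$.
\end{enumerate}

\subsection{The Space}

Pick a uniform $p_0\in\Gamma$. For each $i\in[k]$ independently, pick a uniform type $c_i$, a uniform slot $t_i\in[q]$, and a \emph{depth} $\lambda_i\in\{0,\dots,d\}$ with $\Pr[\lambda_i\ge j]=\theta^j$. For $t'\in[q]^k$ define the \emph{seed}
\[
U(t')=\Big(p_0+\sum_{i=1}^kg_{c_i,t'_i}\,;\ z_{c_1,t'_1},\dots,z_{c_k,t'_k}\Big).
\]
We view a seed $(p;z_1,\dots,z_k)$ as the tuple of variables $(p,z_i)$. Write $U=U(t)$ and $I_j=\{i:\lambda_i\ge j\}$. Let $X_j$ be the set of all variables in the seeds $U(t')$ for which $t'$ agrees with $t$ outside $I_j$. Then
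\[
X_1\supseteq X_2\supseteq\dots\supseteq X_d\supseteq U,\qquad |X_1|\le kq^k .
\]

Let $\Sat(X)$ be the set of assignments to $X$ that satisfy all constraints contained in $X$. If $X'\subseteq X$, we regard a function on $\Sat(X')$ as a function on $\Sat(X)$ by restriction. The points of $\cY$ are the pairs $(X,\phi)$, where $X$ is a possible value of some $X_j$ and $\phi:\Sat(X)\to\Z_M$. If some such $\Sat(X)$ is empty, the formula is unsatisfiable and we output a one-point space instead.

The group $\Z_M$ acts by adding constants. The distance is the shortest path distance for two kinds of links:
\begin{itemize}
\item a link of length $1$ between $(X,\phi)$ and $(X,\phi')$, when $\phi$ and $\phi'$ are everywhere within distance $1$;
\item a link of length $0$ between $(X',\phi)$ and $(X,\phi)$, when $X'\subseteq X$.
\end{itemize}

Finally, pick independent levels $\ell_1,\dots,\ell_d$ and independent uniform strings $s_1,\dots,s_d$ over $\{0,\dots,M-1\}$ of length $|\Sigma|^{kq^k}$. Using a fixed ordering of each set $\Sat(X)$, read $s_j$ as a function on $\Sat(X_j)$. Define
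\[
\Phi(a)=\sum_{j=1}^d\min\{\ell_j,\ s_j(a|_{X_j})\}\pmod M,\qquad a\in\Sat(X_1).
\]
Let $\cS$ realize the distribution of $(X_1,\Phi)$ shifted by a uniform element of $\Z_M$. Apart from $p_0$ and the $c_i$, all choices have fixed rational probabilities. So $|\cS|$ and $|\cY|$ are $O(|\Gamma||\cC|^k)$, as required.

If $x$ satisfies the periodic instance, then $\varphi(X,\phi)=\phi(x|_X)$ is equivariant and $1$-Lipschitz. This proves the first part of Theorem~\ref{t:phase}.

For the second part, let $f$ be as in the theorem with $\E_{\cS}f^2>\sigma$. Replacing $f$ by a shift, we may assume that $\E f(X_1,\Phi)^2>\sigma$. We will construct lists that $\xi$-cover a $\delta$ fraction of the constraints.

\subsection{Decoding}

For $j\in[d]$ and $\psi:\Sat(X_j)\to\Z_M$ put $F_j(\psi)=f(X_1,\Phi+\psi)$. Since $f$ sums to zero on orbits, $\hat F_j(w)=0$ whenever $\sum_aw_a=0$ in $\Z_M$.

Define a measure $\pi$ on $\Sat(X_d)$ as follows. Pick a uniform $j$, pick $w$ with weight $|\hat F_j(w)|^2$, pick a uniform $a$ in the support of $w$, and output $a|_{X_d}$. The total mass is at most $1$. Let $\pi_U$ be the image of $\pi$ under restriction to $U$.

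\begin{lemma}[Heavy assignment]\label{l:heavy}
With probability at least $\sigma/8$ there is $a\in\Sat(X_d)$ with $\pi(a)\ge\tau$.
\end{lemma}
\begin{proof}
Suppose that some $j\le d/2$ has $\ell_j=M-1$, and let $j_*$ be the first. Condition on everything except $s=s_{j_*}$. Then $G(s)=f(X_1,\Phi)$ is an $(L/M)$-Lipschitz function of a uniform $s\in\Z_M^{\Sat(X_{j_*})}$. Let $H$ be the set given by Lemma~\ref{l:junta}.

For $j\ge j_*$ we have $F_j(\psi)=G(s+\psi)$. Let $w\mapsto w'$ sum the entries of $w$ over the fibers of restriction to $X_j$. By orthogonality,
\[
\E_s|\hat F_j(v)|^2=\sum_{w:\,w'=v}|\hat G(w)|^2 .
\]
If $\hat G(w)\ne0$, then the entries of $w$ have nonzero sum, so $w'\ne0$. If moreover $w$ is supported in $H$, then $w'$ is supported in $H|_{X_j}$. At least half of the indices $j$ satisfy $j\ge j_*$, so
\[
\E_s\,\pi(H|_{X_d})\ge\tfrac12(\E_sG^2-\sigma/4).
\]
Take $H=\emptyset$ when $j_*$ does not exist. Removing the conditioning gives $\E\,\pi(H|_{X_d})\ge\frac12(\sigma-\sigma/4-\sigma/4)=\sigma/4$. Thus $\pi(H|_{X_d})\ge\sigma/8$ with probability at least $\sigma/8$. Since $|H|\le Q$, the lemma follows.
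\end{proof}

From now until the end of Section~\ref{s:lists}, condition on the seed $U$. Its location is uniform and independent of the $c_i,t_i,\lambda_i$. Hence the triples $(c_i,t_i,\lambda_i)$ remain independent, and the depths keep their distribution. Put
\[
\omega_j=\big(I_j,\ (c_i,t_i)_{i\in I_j},\ s_j\big),\qquad \omega=(\omega_1,\dots,\omega_d),\qquad \ell=(\ell_1,\dots,\ell_d).
\]
The set $X_j$ is determined by $U$ and $\omega_j$. So $\pi_U$ is a function of the independent variables $\omega$ and $\ell$. Let $\mu$ be the law of $\omega$. A \emph{$j$-fiber} is a maximal subset of the support of $\mu$ on which all coordinates other than $\omega_j$ are constant.

\begin{lemma}[Stability]\label{l:stable}
Each of the following moves changes every value $\pi_U(b)$ by at most $\tau/2$:
\begin{enumerate}
\item lowering a positive level $\ell_j$ by one;
\item changing $\omega$ within its $j$-fiber, when $\ell_j=0$.
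\end{enumerate}
\end{lemma}
\begin{proof}
The first move changes $\Phi$ by at most $1$ everywhere, so it changes each $F_i$ by at most $L/M$. By Cauchy--Schwarz and Parseval, the weights $|\hat F_i(w)|^2$ change by at most $2L/M\le\tau/2$ in total.

The second move leaves $F_i$ unchanged for every $i\ne j$. For $j>1$ this holds because $X_1$, $X_i$ and $\Phi$ are unchanged. For $j=1$, the function $\Phi+\psi$ is a function on $\Sat(X_2)$. A link of length zero then gives $F_i(\psi)=f(X_2,\Phi+\psi)$, which does not involve $\omega_1$. The index $j$ contributes at most $1/d\le\tau/2$ to $\pi_U(b)$.
\end{proof}

\subsection{Lists That Depend Only On The Seed}\label{s:lists}

\begin{lemma}[Large cores]\label{l:core}
Suppose that a nonempty set $C$ has conditional measure at least $\kappa$ in every fiber that it meets, for all $j$. Then $\mu(C)\ge\kappa^d/2$.
\end{lemma}
\begin{proof}
Let $E_j$ average over $j$-fibers, and let $P=E_dE_{d-1}\cdots E_1$. This is the Markov operator that resamples $\omega_d,\omega_{d-1},\dots,\omega_1$ in turn. We claim that $P$ has norm at most $2\sqrt{d\theta}$ on functions of mean zero.

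The operator is a tensor product, with one factor that resamples all the strings $s_j$ and one factor for each $i\in[k]$. It suffices to bound the factor $P_i$. Its state is either ``depth $0$'' or a triple $(c_i,t_i,\lambda_i)$ with $\lambda_i\ge1$.

Resampling $\omega_j$ affects this state only if $\lambda_i\in\{j-1,j\}$. In that case the new depth is $j-1$ with probability at least $1-\theta$. So from any starting state the sweep ends at depth $0$ with probability at least $1-d\theta$. The stationary measure gives depth $0$ probability $1-\theta$.

Writing $\Pi$ for the expectation operator, we get $\|P_i-\Pi\|_{\infty\to\infty}\le2d\theta$. Also $\|P_i-\Pi\|_{1\to1}\le2$. Interpolation proves the claim.

By hypothesis $E_j1_C\ge\kappa1_C$ for each $j$. Therefore
\[
\kappa^d\mu(C)\le\langle1_C,P1_C\rangle\le\mu(C)^2+2\sqrt{d\theta}\,\mu(C),
\]
and $2\sqrt{d\theta}\le\kappa^d/2$.
\end{proof}

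\begin{lemma}[List lemma]\label{l:lists}
There is a list $\cL(U)$ of at most $\Lambda$ assignments to $U$ such that
\[
\Pr_{\omega,\ell}\big[\text{some }b\notin\cL(U)\text{ has }\pi_U(b)\ge\tau\big]\le\xi_0 .
\]
\end{lemma}
\begin{proof}
For an assignment $b$ to $U$, define the events
\[
A_b=\{\pi_U(b)\ge\tau\},\qquad A_b^+=\{\pi_U(b)\ge\tau/2\}.
\]
Since $\pi_U$ has mass at most $1$, we have $\sum_b\Pr[A_b]\le1/\tau$ and $\sum_b\Pr[A_b^+]\le2/\tau$.

Let $\Omega_b$ be the set of $\omega$ such that $(\omega,\ell)\in A_b$ for some $\ell$. Then $\mu(\Omega_b)\le\Pr[A_b]/\nu_0$. So the list $\cL(U)=\{b:\mu(\Omega_b)\ge\kappa^d/2\}$ has size at most $\Lambda$.

Fix $b\notin\cL(U)$. Starting from $\Omega_b$, repeatedly find a fiber in which the current set has positive conditional measure below $\kappa$, and remove all of its points in that fiber. By Lemma~\ref{l:core}, this ends with the empty set. Let $\Omega_{b,j}$ be the set of points removed through $j$-fibers. These sets partition $\Omega_b$. No fiber is used twice, so $\Omega_{b,j}$ has conditional measure below $\kappa$ in every $j$-fiber.

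Each point $(\omega,\ell)\in A_b$ now has an index $j$, defined by $\omega\in\Omega_{b,j}$. The index depends on $\omega$ alone. We split $A_b$ according to whether $\ell_j$ is positive.

If $\ell_j>0$, lower it by one. By Lemma~\ref{l:stable} the new point lies in $A_b^+$, and its probability is $B$ times as large. This map is injective, because $\omega$ is unchanged and determines $j$. These points therefore have total probability at most $\Pr[A_b^+]/B$.

If $\ell_j=0$, then by Lemma~\ref{l:stable} the whole $j$-fiber of $\omega$, paired with the same $\ell$, lies in $A_b^+$. The points of index $j$ fill less than a $\kappa$ fraction of that fiber. Summing over $j$, these points have total probability at most $d\kappa\Pr[A_b^+]$.

Altogether,
\[
\sum_{b\notin\cL(U)}\Pr[A_b]\le\Big(\frac1B+d\kappa\Big)\frac2\tau\le\xi_0 .\qedhere
\]
\end{proof}

\subsection{Finishing The Proof}

We no longer condition on the seed. With probability at least $1-\sigma/16$ the set $I_d$ is nonempty, and then we let $i=\min I_d$. Changing $t_i$ changes the seed, but it does not change $X_1,\dots,X_d$, $\Phi$ or $\pi$.

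Call a slot $t\in[q]$ \emph{bad} if the exceptional event of Lemma~\ref{l:lists} occurs when we set $t_i=t$. Since $t_i$ is uniform given all the other choices, the expected fraction of bad slots is at most $\xi_0$. So more than a $\xi$ fraction are bad with probability at most $\xi_0/\xi=\sigma/32$.

By Lemma~\ref{l:heavy}, with probability at least $\sigma/32$ the following all hold: $I_d$ is nonempty, some $a$ has $\pi(a)\ge\tau$, and at most a $\xi$ fraction of the slots are bad. Fix the depths and the pairs $(c_{i'},t_{i'})$ for $i'\ne i$ so that this event still has probability at least $\sigma/32$. Put
\[
p'=p_0+\sum_{i'\ne i}g_{c_{i'},t_{i'}}.
\]
Then $(p',c_i)$ is a uniformly random constraint. Its $t$-th variable is the $i$-th variable of the seed obtained by setting $t_i=t$. In particular the constraint is contained in $X_d$, so $a$ satisfies it. For each slot that is not bad, the restriction of $a$ to the corresponding seed has mass at least $\tau$, and so belongs to the list of that seed.

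The entries $z_{i'}$ of the seed with $i'\ne i$ are now fixed. Give the variable $(p,z)$ the values it takes in the members of $\cL(p;z_1,\dots,z_{i-1},z,z_{i+1},\dots,z_k)$. (A seed of probability zero has an empty list.) These lists have size at most $\Lambda$, and they $\xi$-cover a $\sigma/32=\delta$ fraction of the constraints. By Theorem~\ref{t:pcp} the formula is satisfiable. This proves Theorem~\ref{t:phase}.

\section{The Periodic PCP}\label{s:pcp}

In this section we prove Theorem~\ref{t:pcp}. The algebraic steps are standard~\cite{PS,BS,BGHSV}. The point is to arrange that the positions read at $p$ are a translate of one fixed pattern. We may assume that $n$ is large, since shorter formulas can be padded.

\subsection{Arithmetization}

Let $m=\lceil\sqrt{\log n}\rceil$, and let $\ell=\log n+O(m)$ be a multiple of $m$ with $2^\ell\ge4n$. Place the occurrences of variables at distinct points of $\F_2^\ell$, with the three occurrences of a clause at $x,x+e_1,x+e_2$ for some $x$. An assignment is a Boolean function $A_0$ on $\F_2^\ell$. It must be invariant under a permutation that cycles through the occurrences of each variable.

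The Bene\v{s} network writes this permutation as a product of $2\ell-1$ stages. In each stage, every point either stays put or is swapped with its neighbor in one fixed direction. Let $A_l$ be the assignment after $l$ stages.

Satisfiability is now equivalent to the solvability, over any field of characteristic two, of $O(\ell)$ equations at each $x$. They express $A_0^2=A_0$, the clause at $x$ if there is one, each stage of the network, and $A_{2\ell-1}=A_0$. Each equation combines $O(1)$ fixed monomials of degree at most three in the values $A_l(x+e)$, where $e\in\{0,e_1,\dots,e_\ell\}$. Only the coefficients depend on $x$ and on the formula.

Take fields $\HH\subseteq\F$ of characteristic two with
\[
\log^8n\le|\HH|\le2\log^8n,\qquad 2^{\ell/m}\log^{10}n\le|\F|\le2^{\ell/m}\log^{O(1)}n .
\]
Identify $\F_2^\ell$ additively with $S^m$, where $S\subseteq\F$ is an $\F_2$-subspace. Extend the coefficients and the $A_l$ to polynomials on $\F^m$ of individual degree below $|S|$. The $j$-th equation becomes a polynomial $C_j$. It vanishes on $S^m$ if and only if
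\begin{equation}\label{e:identity}
C_j(x)=\sum_{i=1}^mB_{j,i}(x)\prod_{s\in S}(x_i-s)
\end{equation}
for some polynomials $B_{j,i}$, which can be taken of degree at most $4m|S|$.

Pack all the $A_l$ and $B_{j,i}$ into one polynomial $P(x,y)$ on $\Gamma=\F^{m+1}$, as its restrictions $P(\cdot,y_1),P(\cdot,y_2),\dots$ to fixed distinct values $y_l\in\F$. It has degree at most $\Delta$ for some $\Delta=O(m|S|)$ with $\Delta\ge4m|S|$. The ratio $|\Gamma|/n$ is small.

\subsection{Translation Invariant Views}

Fix a curve $\gamma:\F\to\F^m\times\{0\}$ of degree at most $\ell$ that passes through $0,e_1,\dots,e_\ell$. Let $G$ be the multiset of offsets
\[
\gamma(t)+s_0(0,\dots,0,1)+s_1h_1+s_2h_2,\qquad h_1,h_2\in\HH^{m+1},\quad t,s_0,s_1,s_2\in\F .
\]
Its size is small. A \emph{view} is a function $Q:G\to\F$, intended to be $g\mapsto P(p+g)$. A view is \emph{valid} at $p=(x,y)$ if the following hold for each $h_1,h_2$:
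\begin{itemize}
\item $Q$ is a polynomial in $(t,s_0,s_1,s_2)$ of degree at most $\ell\Delta$, and of degree at most $\Delta$ in $(s_1,s_2)$.
\item The identities~\eqref{e:identity} hold at $x$, when each $P(x+e,y_l)$ is read from $Q$ at $\gamma(t)=e$, $s_0=y_l-y$, $s_1=s_2=0$.
\end{itemize}
Validity depends on $p$ only through a string $\data(p)$ of polylogarithmic length. This string lists $y$ and the values at $x$ of the coefficient polynomials and of the products in~\eqref{e:identity}. If the formula is satisfiable, the intended views are valid.

\begin{lemma}\label{l:outer}
If the formula is unsatisfiable, then for every $f:\Gamma\to\F$ and all views $Q_p$,
\[
\Pr_{p\in\Gamma,\,g\in G}\big[Q_p\text{ is valid at }p\text{ and }Q_p(g)=f(p+g)\big]=o(1),
\]
uniformly in $f$ and the views.
\end{lemma}
\begin{proof}
Fix $\beta>0$. Let $\mathcal P$ be the set of polynomials of degree at most $\Delta$ that agree with $f$ on at least a $\beta^2$ fraction of $\Gamma$. By the Johnson bound, $|\mathcal P|\le2/\beta^2$ for large $n$. Call $z$ \emph{explained} if $f(z)=P(z)$ for some $P\in\mathcal P$.

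To each plane assign the polynomial of degree at most $\Delta$ that agrees with $f$ on the most unexplained points. Apply Lemma~\ref{l:ldt} in dimension $m+1$, where $\eps_0=o(1)$. The listed polynomials outside $\mathcal P$ agree with $f$ on at most a $2\beta$ fraction of points in total. So a random plane agrees with $f$ at a random point of it, and that point is unexplained, with probability at most $3\beta+o(1)$.

Once $p,h_1,h_2,t,s_0$ are fixed, a valid view is a polynomial of degree at most $\Delta$ on a plane, and $p+g$ is uniform on that plane. The plane is distributed as in Lemma~\ref{l:ldt}, and its directions are dependent with probability $o(1)$. Hence the same bound $3\beta+o(1)$ holds for agreements of valid views at unexplained points.

At an explained point, an agreement gives $Q_p(g)=P(p+g)$ for some $P\in\mathcal P$. Fix $P$. If for the chosen $h_1,h_2$ the two sides are different polynomials in $(t,s_0,s_1,s_2)$, they agree with probability at most $\ell\Delta/|\F|=o(1)$. If they are the same polynomial, then $P$ satisfies~\eqref{e:identity} at $x$. Because the formula is unsatisfiable, one of these identities fails for $P$ as a polynomial identity. Its degree is at most $4\Delta$, so it holds at a random $x$ with probability $o(1)$.

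The total is $3\beta+o(1)$, and $\beta$ was arbitrary.
\end{proof}

\subsection{Reducing The Alphabet}

Let $E$ be an efficiently computable binary linear code of relative distance at least $1/4$ and polylogarithmic length $b$, large enough to encode a field element or a data string. Consider strings that have a block $E(Q(g))\,E(\mathsf{dat})$ of length $2b$ for each $g\in G$, with the same $\mathsf{dat}$ in all blocks. A circuit of small size accepts exactly those strings of this form in which $Q$ is valid with respect to $\mathsf{dat}$. The circuit does not depend on $p$. Apply Lemma~\ref{l:pcpp} to it.

At each $p$ we expect a bit string $x_p$, indexed by a set $Y$ of small size. It has three parts: a \emph{value} $E(P(p))$, an \emph{input} to the circuit encoding the view at $p$ and $\data(p)$, and a \emph{proof}. There are two kinds of tests at $p$.
\begin{itemize}
\item A \emph{proof test} applies a random test of Lemma~\ref{l:pcpp} to the input and proof in $x_p$.
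\item A \emph{comparison} at $g\in G$ picks a random $o\in[b]$ and reads three bits. It checks that bit $o$ of the first half of block $g$ equals bit $o$ of the value in $x_{p+g}$. It also checks that bit $o$ of the second half equals bit $o$ of $E(\data(p))$.
\end{itemize}

To obtain soundness against lists we query tuples, in the spirit of Feige and Kilian~\cite{FK}. Choose an absolute $\xi>0$ such that $\xi'=2\xi(q_0+3)$ satisfies $2\xi'<\rho_0$ and $\xi'\le1/1000$. Given $\Lambda$ and $\delta$, take $w\ge2\Lambda^2/(\xi\delta)$ and then a sufficiently large constant $u$. The variables are $\Gamma\times Y^w$ and the alphabet is $\{0,1\}^w$. The intended value of $(p;y_1,\dots,y_w)$ is $(x_p(y_1),\dots,x_p(y_w))$.

A type consists of three independent choices.
\begin{enumerate}
\item A list of $u^2$ random proof tests.
\item Random $g_1,\dots,g_u\in G$, with $u$ random comparisons at each $g_a$.
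\item A \emph{hint}, made of a uniform $i\in[w]$ and independent $y_j\sim\mathcal D$ for $j\ne i$. Here $\mathcal D$ is the distribution of the position in $Y$ of a uniformly random one of the $q=(q_0+3)u^2$ bits read by the tests in items 1 and 2.
\end{enumerate}
Each bit $x_{p'}(y)$ read by these tests gives a slot. The slot holds the variable at $p'$ whose tuple is the hint with $y$ inserted in coordinate $i$. The predicate makes three requirements:
\begin{itemize}
\item All slots that read $x_p$ agree outside coordinate $i$.
\item For each $a$, all slots that read $x_{p+g_a}$ agree outside coordinate $i$.
\item The $i$-th coordinates pass all the tests.
\end{itemize}
This is a periodic instance with $Z=Y^w$, and $|Z|$ and $|\cC|$ are small. If the formula is satisfiable, the intended assignment satisfies it.

\subsection{Soundness Against Lists}

Suppose that lists of size at most $\Lambda$ $\xi$-cover a $\delta$ fraction of the constraints. Call coordinate $i$ \emph{critical} for a variable if two members of its list differ only in that coordinate. A variable has at most $\Lambda^2$ critical coordinates.

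In a random slot of a random constraint, the location is uniform and the tuple has law $\mathcal D^w$, independently of $i$. So $i$ is critical for that slot with probability at most $\Lambda^2/w\le\xi\delta/2$. By Markov's inequality we can fix a hint for which at least a $\delta/2$ fraction of the constraints are \emph{good}. This means that they are $\xi$-covered and that $i$ is critical in at most a $\xi$ fraction of their slots.

For $p\in\Gamma$ and $\alpha\in\{0,1\}^{w-1}$ define a string $x_{p,\alpha}\in\{0,1\}^Y$ as follows. Given $y$, look at the list of the variable at $p$ whose tuple is the hint with $y$ inserted. If exactly one member equals $\alpha$ outside coordinate $i$, let $x_{p,\alpha}(y)$ be its $i$-th bit. Otherwise let it be $0$.

Let $\bar x_{p,\alpha}$ be an accepted input nearest to the input part of $x_{p,\alpha}$, and let $Q_{p,\alpha}$ be the view that it encodes. Let $f_\alpha(p)$ be the field element whose encoding is nearest to the value part of $x_{p,\alpha}$.

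Take a good constraint and a covering assignment for it. Outside coordinate $i$, this assignment gives some $\alpha$ at $p$ and some $\alpha_a$ at $p+g_a$. In every slot that is covered and not critical, its $i$-th bit is the corresponding bit of $x_{p,\alpha}$ or $x_{p+g_a,\alpha_a}$. These strings therefore fail at most $2\xi q=\xi'u^2$ of the sampled tests.

There are at most $2^w$ choices for $\alpha$ and for each $\alpha_a$. By Hoeffding's inequality and a union bound, for large $u$ the following hold for all these choices, except with probability $\delta/4$ over the constraint.
\begin{enumerate}
\item The fraction of all proof tests that $x_{p,\alpha}$ fails exceeds the sampled fraction by at most $\xi'$.
\item For each $a$, the same is true of the comparisons at $g_a$ between $x_{p,\alpha}$ and $x_{p+g_a,\alpha_a}$.
\item The relative distance between $x_{p,\alpha}$ and $\bar x_{p,\alpha}$ in block $g_a$, averaged over $a$, exceeds their relative distance on the whole input by at most $\xi'$.
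\end{enumerate}

Consider a good constraint with these three properties. The string $x_{p,\alpha}$ fails at most a $2\xi'<\rho_0$ fraction of the proof tests, so its input is within $1/1000$ of $\bar x_{p,\alpha}$. On average over $a$, both the distance in block $g_a$ and the failure rate of comparisons at $g_a$ are at most $2/1000$. For at least half of the indices $a$, both are at most $1/100$.

For such an $a$, the two halves of block $g_a$ of $\bar x_{p,\alpha}$ are within $3/100$ of the value in $x_{p+g_a,\alpha_a}$ and of $E(\data(p))$, respectively. Since $E$ has distance at least $1/4$, the data encoded by $\bar x_{p,\alpha}$ is $\data(p)$. Thus $Q_{p,\alpha}$ is valid at $p$. For the same reason $Q_{p,\alpha}(g_a)=f_{\alpha_a}(p+g_a)$.

For a uniform $a$, the pair $(p,g_a)$ is uniform in $\Gamma\times G$. Hence there are fixed $\alpha,\alpha'$ with
\[
\Pr_{p,g}\big[Q_{p,\alpha}\text{ is valid at }p\text{ and }Q_{p,\alpha}(g)=f_{\alpha'}(p+g)\big]\ge\frac{\delta}{8\cdot4^w}.
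\]
The right side is a positive constant, so by Lemma~\ref{l:outer} the formula is satisfiable. This proves Theorem~\ref{t:pcp}, and with it Theorems~\ref{t:phase} and~\ref{t:main}.

\end{document}
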